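# LOCALIZATION IN ALL LANDAU BANDS AT INTEGER FLUX, AND LEVITATION IN WEAK FIELDS, FOR DELTA IMPURITIES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an electron in the plane, in a uniform magnetic field, scattered by point impurities of independent random strengths. The strengths may have any bounded law smeared by an arbitrarily narrow Lorentzian, and the size of the disorder is unrestricted. If the impurities form a lattice with an integer number of flux quanta per cell, we prove that the whole spectrum is pure point, that every energy other than a Landau level is exponentially localized, and that the Hall conductance is the ideal staircase. With one flux quantum per cell, the Landau levels are not eigenvalues and the localization length diverges at each of them. Every Landau band then has exactly one delocalized energy. For generic periodic arrangements of impurities we also prove that the delocalized energies leave every half-line $(-\infty,E]$ as the field tends to zero. The proof relates the Hamiltonian to a symmetric scattering network whose conductance decreases from scale to scale.

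## 1 Introduction

The theory of the integer quantum Hall effect makes two predictions about an electron in a planar random potential and a uniform magnetic field $B$. The first is that each Landau band contains exactly one energy at which the localization length diverges, all other states being localized. The second, due to Khmelnitskii [Kh] and Laughlin [La], is that these energies float up to infinity as $B\to0$, in agreement with complete localization at $B=0$ [AALR]. Rigorous work has established localization near the band edges [CH, W] and the existence of at least one delocalized energy in a band [GKS1, GKS2]. These results do not determine how large the delocalized set is.

Dorlas, Macris and Pulé [DMP] reached the band centres for the formal Hamiltonian
$$H=(-i\nabla-A)^2+\sum_{y\in\mathbb Z^2}\omega_y\,\delta(x-y).$$
In the lowest $N$ bands, and above a field depending on $N$, they found infinitely degenerate Landau levels and a bounded localization length. They expected something different at higher energies. For weaker fields they pointed to simulations in which the degenerate levels are absent and the localization length diverges, and they asked what lies between the two regimes.

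We treat all energies and all disorder strengths whenever the flux $\Phi$ per impurity is an integer. Every energy off the Landau levels is localized, and the Hall conductance counts the Landau levels below the Fermi energy. For $\Phi\ge2$ the Landau levels are infinitely degenerate. For $\Phi=1$ they are not eigenvalues, and they are exactly the delocalized energies. The first prediction therefore holds in every band of a model with independent short-range disorder. We know of no earlier proof of it for such a model. We then prove the second prediction for generic periodic sets of impurities, in the following form: below any given energy, all states are localized and carry no Hall current once $B$ is small enough.

Point interactions are treated in [AGHH], and in a magnetic field in [Ge]. Localization for random point interactions is known at negative energies when $B=0$ [HKK], and in strong fields [DMP, PS]. The density of states in the lowest Landau level was computed in [BGI]. The states that avoid all the impurities were studied in [IGB].

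Our method is as follows. Averaging over a Cauchy variable turns an impurity into an absorber [Ll], or an open port of a scattering matrix $S$. The Hamiltonian is recovered by closing each port with a uniform random phase. At integer flux $S$ is symmetric, although $H$ is not invariant under time reversal. The numbers $|S_{ij}|^2$ are then the conductances of an electrical network, whose energy decreases on average when a port is closed.

This monotonicity (Lemma 5.1(a)) is in the recent preprint [O], as is the plan of proving that the energy of linear functions tends to zero and then passing to fractional moments. The averaged closing rule is Büttiker's voltage probe formula [Bu]. The preprint [O] obtains pure point spectrum for the nearest-neighbour Anderson model on $\mathbb Z^2$ with uniform potential. It has no magnetic field and does not assert exponential or dynamical localization. We use none of its theorems. Our argument that the energy vanishes is different. It rests on a rigidity property of triples of ports, which forces a definite loss of energy at each change of scale. It is combined with a subadditivity argument of the kind used in homogenization [AS]. The bounds are uniform over a class of matrices of infinite range, and this lets us vary the field, the energy and the coupling.

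The limits of the results should be stated. Our laws have Lorentzian tails, so they approximate the compactly supported laws of [DMP] but do not include them. Non-integer flux is reached only near an integer, on compact sets of energies. We do not claim that the transition at $\Phi=1$ lies in the universality class of the generic plateau transition, which remains open. Finally, we do not prove that delocalized energies survive at some finite height when $B$ is small.

Section 2 defines the model and ends with the two main theorems. Section 3 deals with the Landau levels, and Section 4 reduces the problem to a network. Section 5 contains the central estimate, which Section 6 converts into exponential decay. Section 7 computes the Hall conductance and completes the proofs. Two technical points are left to the appendices.

## 2 Definition of the Hamiltonian

Let $\mathcal L\subset\mathbb R^2$ be a lattice with cell $\mathcal C$. The set $\mathcal Y$ of impurities is a finite union of translates of $\mathcal L$. For $x\in\mathcal L$, let $\chi_x$ be the indicator of $x+\mathcal C$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm. The positive constants $c,C,\mu$ may change from line to line.

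Let $H_0=(-i\nabla-A)^2$ with $A=\frac B2(-x_2,x_1)$ and $B\ge0$. For $B>0$ the Landau levels are $E_n=(2n+1)B$, with projections $\Pi_n$. The flux per cell is $\Phi=B|\mathcal C|/2\pi$. The kernel of $G_0(\zeta)=(H_0-\zeta)^{-1}$ is $e^{iB\,x'\wedge x/2}g(|x-x'|)$. The function $g$ decays exponentially and is real for real $\zeta$. For $\operatorname{Re}\zeta<0$,
$$g(r)=\int_0^\infty e^{\zeta u}\frac{B}{4\pi\sinh Bu}\exp\Big(-\frac B4r^2\coth Bu\Big)du .\tag{2.1}$$

Define $\gamma(\zeta):\ell^2(\mathcal Y)\to L^2$ by $\gamma(\zeta)\xi=\sum_y\xi_yG_0(\zeta;\cdot,y)$. Let $Q(\zeta)$ be the matrix with off-diagonal entries $G_0(\zeta;y,y')$ and diagonal entries $\lim_{r\to0}(g(r)+\frac1{2\pi}\ln r)$. Write $G_*,\gamma_*,Q_*$ for these operators at a reference energy $-\lambda$, and put $k=\zeta+\lambda$. The resolvent identity gives
$$\gamma(\zeta)=(1+kG_0(\zeta))\gamma_*,\qquad Q(\zeta)=Q_*+k\gamma_*^*\gamma(\zeta),\qquad \operatorname{Im}Q(\zeta)=\operatorname{Im}\zeta\;\gamma(\zeta)^*\gamma(\zeta).\tag{2.2}$$
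We take $\lambda$ large, depending on the bounded range of fields and energies considered. Then $\operatorname{Re}k\ge1$, and $\gamma_*^*\gamma_*$ is dominated by its diagonal, so $\gamma_*$ is bounded below.

Given a real diagonal matrix $\alpha=(\alpha_y)$, the Hamiltonian is defined by
$$(H+\lambda)(G_*h+\gamma_*\xi)=h\qquad\text{for }h\in L^2,\ \xi\in\ell^2\text{ with }\gamma_*^*h+Q_*\xi=\alpha\xi .$$
It is self-adjoint and independent of $\lambda$. Its resolvent is given by Krein's formula [AGHH, Ge, DMP]:
$$G(\zeta)=G_0(\zeta)+\gamma(\zeta)(\alpha-Q(\zeta))^{-1}\gamma(\bar\zeta)^*.\tag{2.3}$$
The number $\alpha_y$ is an affine function of the inverse strength $1/\omega_y$. We shall also use $H^t$, $0<t\le1$, obtained by replacing $\alpha$ by $\alpha/t$, and we set $H^0=H_0$.

We assume that the $\alpha_y$ are i.i.d. with density
$$\int_{\mathcal K}\frac{\operatorname{Im}z}{\pi|\alpha-z|^2}\,\nu(dz),\tag{2.4}$$
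where $\nu$ is a probability measure on a compact subset $\mathcal K$ of the open upper half-plane. This class of laws is invariant under real Möbius maps. It therefore contains the case in which $\omega_y$ is any bounded random variable plus an independent Cauchy variable of any width. We sample $\alpha_y$ by first choosing $z_y$ with law $\nu$. Given the $z_y$, the phases
$$\theta_y=\frac{\alpha_y-\bar z_y}{\alpha_y-z_y}$$
are independent and uniform on the circle.

Let $P_I$ denote the spectral projections of $H$. By (2.2) and (2.3), $\|G(i)\chi_x\|_2$ is bounded uniformly in $\alpha$ and $x$. Hence, if $I$ is bounded and $u$ is a function supported in $I$ with $|u|\le1$, then
$$\|P_I\chi_x\|_2\le C,\qquad \|\chi_xu(H)\chi_{x'}\|_2^2\le C\|\chi_xu(H)\chi_{x'}\|.\tag{2.5}$$
The second bound follows from the first by interpolation with the trace norm.

We call a bounded interval $I$ *localized* if the spectrum in $I$ is almost surely pure point and
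$$\mathbb E\sum_{E\in I}\|\chi_xP_{\{E\}}\chi_{x'}\|\le Ce^{-\mu|x-x'|}.\tag{2.6}$$
Then the eigenspaces are spanned by exponentially decaying functions, and $\mathbb E\sup_\tau\|\chi_xe^{-i\tau H}P_I\chi_{x'}\|$ obeys the same bound. The root mean square range of the states in $I$ is $\ell(I)$, where
$$\ell(I)^2=\frac{\sum_x|x|^2\,\mathbb E\|\chi_xP_I\chi_0\|_2^2}{\mathbb E\|P_I\chi_0\|_2^2}.$$

Let $P$ be an ergodic family of projections, covariant under the magnetic translations of $\mathcal L$. Suppose that $\|P\chi_0\|_2$ is bounded and that $\mathbb E\|\chi_xP\chi_0\|$ decays exponentially. Its Chern number is
$$\mathrm{Ch}(P)=\pm\frac{2\pi i}{|\mathcal C|}\sum_{x,x'}(x\wedge x')\,\mathbb E\operatorname{tr}(\chi_0P\chi_xP\chi_{x'}P\chi_0).\tag{2.7}$$
We use three known facts [BES, ASS, AG, GKS2]. First, $\mathrm{Ch}(P)$ is an integer. Second, with a suitable choice of sign, a sum of $n$ Landau projections has Chern number $n$. Third,
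$$|\mathrm{Ch}(P)|\le C\sum_x|x|^2\,\mathbb E\|\chi_xP\chi_0\|_2^2.\tag{2.8}$$
The number $\mathrm{Ch}(P_{(E',E]})$ is the change in the Hall conductance, in units of $e^2/h$, between the Fermi energies $E'$ and $E$.

We can now state the main theorems. The assertions about the eigenvalues $E_n$ are proved in Lemma 3.1, Theorem 2.2(b) in Lemma B.2, and the rest in Section 7.

**Theorem 2.1** *Let $\mathcal Y=\mathcal L$, let $\Phi$ be a positive integer, and let the law be any law of the form (2.4).*

*(a) With probability one the spectrum of $H$ is pure point. Every compact interval containing no Landau level is localized.*

*(b) If $E'<E$ are not Landau levels, then $\mathrm{Ch}(P_{(E',E]})$ is the number of Landau levels between them.*

*(c) If $\Phi\ge2$, every $E_n$ is an eigenvalue of infinite multiplicity. If $\Phi=1$, no $E_n$ is an eigenvalue, no neighbourhood of $E_n$ is localized, and $\ell((E_n-\delta,E_n+\delta])\to\infty$ as $\delta\downarrow0$.*

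*(d) The localization of a given interval in (a), and the value of a given Chern number in (b), persist for all fields close enough to $B$.*

**Theorem 2.2** *Let the law be any law of the form (2.4).*

*(a) Suppose that no nonzero Bloch solution of $-\nabla^2\psi=E\psi$ with $E\le E_*$ vanishes on $\mathcal Y$. Then there is $B_0>0$ such that, for $0\le B\le B_0$, every compact interval $I\subset(-\infty,E_*]$ is localized and $\mathrm{Ch}(P_I)=0$.*

*(b) This hypothesis holds for every $E_*$, for almost every lattice and almost every choice of three impurities in its cell. For $\mathcal Y=\mathbb Z^2$ it holds if and only if $E_*<\pi^2$.*

*(c) For every $\mathcal Y$ there is $B_1$ such that $\mathrm{Ch}(P_{(0,2B]})=1$ for $B\ge B_1$.*

Thus, for a generic $\mathcal Y$ and any large fixed Fermi energy $E$, lowering the field from $E/2$ towards zero takes the system from the first plateau back to an insulator with zero Hall conductance.

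## 3 The Landau Levels

The following lemma holds for every $\alpha$. For the lowest level at $\Phi=1$, it rests on the completeness of the von Neumann lattice of coherent states [Pe].

**Lemma 3.1** *Let $\mathcal Y=\mathcal L$ and $\Phi\in\mathbb N$. Then $E_n$ is an eigenvalue of infinite multiplicity if $\Phi\ge2$, and is not an eigenvalue if $\Phi=1$.*

**Proof:** Define $J:\ell^2(\mathcal L)\to\operatorname{Ran}\Pi_n$ by $J|y\rangle=\Pi_n(\cdot,y)$, so that $J^*\psi=\psi|_{\mathcal L}$. In lattice coordinates, the matrix $J^*J$ has entries $(-1)^{\Phi\,y\wedge y'}$ times a rapidly decaying function of $y-y'$. Conjugation by the signs $(-1)^{\Phi y_1y_2}$ makes it a convolution. Its symbol is real-analytic with positive mean, so $J$ is injective.

Write $J=U|J|$. The vectors $U|y\rangle$ are, up to phases, the magnetic translates of one unit vector. Hence $\operatorname{tr}\chi_0UU^*\chi_0=1$. The covariant projection $\Pi_n-UU^*$ onto $\ker J^*$ therefore has trace $\Phi-1$ per cell. Elements of $\ker J^*$ are eigenfunctions of $H$ with $\xi=0$. This settles the case $\Phi\ge2$.

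Conversely, let $\psi=G_*h+\gamma_*\xi$ satisfy $H\psi=E_n\psi$. Then $(1-(E_n+\lambda)G_*)\psi=\gamma_*\xi$. Applying $\Pi_n$ gives $J\xi=0$, so $\xi=0$ and $\psi\in\operatorname{Ran}\Pi_n$. The boundary condition now says that $J^*\psi=0$. If $\Phi=1$, this forces $\psi=0$. $\square$

## 4 Reduction to a Network

At $B=0$ the matrix $Q(\zeta)$ is singular on the positive axis. We therefore work on $L^2\oplus\ell^2(\mathcal Y)$ with
$$M(\alpha)=\begin{pmatrix}k^{-1}-G_*&-\sqrt t\,\gamma_*\\-\sqrt t\,\gamma_*^*&\alpha-tQ_*\end{pmatrix}.$$
Its off-diagonal blocks between cells decay exponentially. For $\zeta\notin\sigma(H_0)$, the upper left entry has inverse $k+k^2G_0(\zeta)$, and by (2.2) its Schur complement is $\alpha-tQ(\zeta)$. So, if $G$ is the resolvent of $H^t$,
$$(M(\alpha)^{-1})_{11}=k+k^2G(\zeta).\tag{4.1}$$

The *open system* is obtained by replacing $\alpha_y$ by $\bar z_y$. Put
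$$N=M(\bar z)^{-1},\qquad\beta=\operatorname{diag}\sqrt{2\operatorname{Im}z_y},\qquad S=1+i\beta N_{22}\beta,\qquad\Theta=\operatorname{diag}\theta_y,\qquad\Gamma=(\Theta^{-1}-S)^{-1}.$$
The matrix $S$ does not depend on $\Theta$.

**Lemma 4.1** *Let $\eta=\operatorname{Im}\zeta\ge0$ and suppose that $N$ exists. Then $S$ is an isometry if $\eta=0$, and in general $1-\|S\|^2\ge ct\eta$. If $t\eta>0$, then*
$$k+k^2G(\zeta)=N_{11}+iN_{12}\,\beta\Gamma\beta\,N_{21}.\tag{4.2}$$

**Proof:** Since $\operatorname{Im}N=-N^*(\operatorname{Im}M(\bar z))N$, we have
$$1-S^*S=2\eta|k|^{-2}\beta N_{12}^*N_{12}\beta.$$
Let $(h,\xi')=N(0,\xi)$. As $\gamma_*$ is bounded below, the first row of $M(\bar z)$ gives $\sqrt t\|\xi'\|\le C\|h\|$. The second row then gives $\sqrt t\|\xi\|\le C\|h\|$. This proves the first two claims. Finally,
$$\Theta^{-1}-S=-i\beta\big((\alpha-\bar z)^{-1}+N_{22}\big)\beta,$$
so (4.2) follows from (4.1) and the resolvent identity for $M(\alpha)-M(\bar z)$. $\square$

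Let $\mathcal S=\mathcal S(C_0,\kappa)$ be the class of contractions on $\ell^2(\mathcal Y)$ with $|S_{xy}|\le C_0e^{-\kappa|x-y|}$. The next theorem is proved in Sections 5 and 6. It says that a network which is locally almost symmetric and unitary is localized.

**Theorem 4.2** *There are $R,\delta,\mu,C>0$, depending only on $\mathcal Y,C_0,\kappa$, with the following property. Let $S\in\mathcal S$ and $\|S\|<1$. Suppose that for each $x\in\mathcal Y$ there are a symmetric unitary $S'\in\mathcal S$ and a diagonal unitary $D$ such that*
$$|(DSD^*-S')_{yy'}|\le\delta\qquad\text{whenever }|y-x|_\infty,\ |y'-x|_\infty\le R.$$
*Then, for independent uniform phases,*
$$(1-\|S\|^2)\,\mathbb E|\Gamma(y,x)|^2\le\mathbb E|\Gamma(y,x)|^{1/4}\le Ce^{-\mu|x-y|}.$$

Fix $B$ and a set $T\subset(0,1]$. We call $E$ *regular on $T$* if there are $\eta_0,C_0,\kappa>0$ such that $\|N\|\le C_0$ and $S$ satisfies the hypotheses of Theorem 4.2, whenever $|\operatorname{Re}\zeta-E|<\eta_0$, $0<\operatorname{Im}\zeta<\eta_0$, $t\in T$ and $z\in\mathcal K^{\mathcal Y}$. The following proposition is proved in Appendix A.

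**Proposition 4.3**

*(i) If $\mathcal Y=\mathcal L$, $\Phi\in\mathbb N$ and $E$ is not a Landau level, then $E$ is regular on $(0,1]$.*

*(ii) If $B=0$ and no Bloch wave of energy $E$ vanishes on $\mathcal Y$, then $E$ is regular on $\{1\}$.*

*In both cases the conclusion extends to all fields and energies in a neighbourhood of $(B,E)$.*

*(iii) There are $E_-$ and $B_1$ such that the following energies are regular on $(0,1]$: every $E\le E_-$ at any field, and $E=0$ and $E=2B$ when $B\ge B_1$.*

**Proposition 4.4** *Let $E$ be regular on $T$. Then, uniformly for $t\in T$ and $\zeta$ as above,*
$$\mathbb E\|\chi_xG(\zeta)\chi_{x'}\|^{1/4}\le Ce^{-\mu|x-x'|}.\tag{4.3}$$
*For each $t\in T$, the energy $E$ is almost surely not an eigenvalue. If $1\in T$, a neighbourhood of $E$ is localized for $H$.*

**Proof:** The blocks of $N$ decay exponentially by Lemma A.1. Hence (4.2) gives
$$\|\chi_xG\chi_{x'}\|\le Ce^{-\mu|x-x'|}+C\sum_{y,y'}e^{-\mu|x-y|}|\Gamma(y,y')|e^{-\mu|y'-x'|}.$$
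Apply Theorem 4.2 conditionally on $z$. This gives (4.3), which excludes an eigenvalue at $E$ by Fatou's lemma. For $t=1$, Lemma 4.1 and Minkowski's inequality also give, on an open interval $I\ni E$,
$$\mathbb E\,\frac\eta\pi\int_I\|\chi_xG(E'+i\eta)\chi_{x'}\|^2dE'\le Ce^{-\mu|x-x'|}.\tag{4.4}$$

We continue as in [Gr]. Let $\psi$ be supported in one cell. The RAGE theorem applies because $G(i)\chi_x$ is compact. It shows that the continuous spectral mass of $\psi$ in $I$ is
$$\lim_{L\to\infty}\liminf_{\eta\downarrow0}\frac\eta\pi\int_I\sum_{|x|>L}\|\chi_xG(E'+i\eta)\psi\|^2dE'.$$
By (4.4) this vanishes almost surely.

Next, $\eta G(E'+\eta u+i\eta)\to-P_{\{E'\}}/(u+i)$ strongly as $\eta\downarrow0$. By Fatou's lemma, the right side of (4.4) therefore bounds $\mathbb E\sum_{E'\in I}\|\chi_xP_{\{E'\}}\chi_{x'}\|^2$. Writing $P_{\{E'\}}=\sum_vP_{\{E'\}}\chi_vP_{\{E'\}}$ and using the Schwarz inequality gives (2.6). $\square$

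## 5 The Energy of a Symmetric Network

A *network* is a symmetric unitary matrix $S$ with exponentially decaying entries, indexed by a subset of $\mathcal Y$ whose elements we call ports. Put
$$\rho_{ij}=|S_{ij}|^2,\qquad\rho(j,A)=\sum_{i\in A}\rho_{ij},\qquad m_p=1-\rho_{pp},\qquad m(A)=\sum_{p\in A}m_p .$$
The matrix $\rho$ is symmetric, with unit row sums.

To *close* a finite set $A$ is to require that the incoming amplitude at each $p\in A$ be $\theta_p$ times the outgoing one. The scattering matrix of the remaining ports is then
$$S^A=S_{A^cA^c}+S_{A^cA}\Gamma_AS_{AA^c},\qquad\Gamma_A=(\Theta_A^{-1}-S_{AA})^{-1}.$$
This is defined for almost every $\theta$, and ports may be closed in any order. Closing takes contractions to contractions and networks to networks.

In the open polydisc $S^A$ is a bounded analytic function of the phases, so $\mathbb ES^A=S_{A^cA^c}$. Extend its columns by zero on $A$. Since all columns are unit vectors,
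$$\mathbb E\big\|S^A|j\rangle-S|j\rangle\big\|^2=2\rho(j,A),\qquad j\notin A.\tag{5.1}$$

Let $f$ be a function from the ports to $\mathbb R$ or $\mathbb R^3$, constant outside a finite set. Define
$$e_p=\sum_j\rho_{pj}|f_j-f_p|^2,\qquad d_p=\sum_j\rho_{pj}(f_j-f_p),\qquad\mathcal E(S)=\frac12\sum_pe_p.$$
For a smooth symmetric function $\Psi$ with $\Psi(u,u)=0$, put $\langle\Psi\rangle=\frac12\sum\rho_{ij}\Psi(f_i,f_j)$. Closing a port with $m_p=0$ changes nothing, and we ignore such ports.

**Lemma 5.1** *Close one port $p$ with a uniform phase.*

*(a) The change in $\mathcal E$ has mean $-|d_p|^2/m_p$ and variance at most $12e_p^2/m_p$.*

*(b) The mean change in $\langle\Psi\rangle$ is at most $C(|d_p|^2/m_p+e_p^{3/2}m_p^{-1/2})$ in modulus, where $C$ depends on $\Psi$ and $\sup|f|$.*

*(c) For $q\ne p$ we have $\mathbb Em_q(S^p)\le m_q$. Moreover $\sum_{q\neq p}|m_q(S^p)-m_q|\le4$ for every value of the phase.*

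**Proof:** We have $S^p_{ij}=S_{ij}+\tau S_{ip}S_{pj}$, where $\tau=\theta_p/(1-S_{pp}\theta_p)$. Here
$$\mathbb E\tau=\mathbb E\tau^2=0,\qquad\mathbb E|\tau|^2=1/m_p,\qquad|\tau|\le2/m_p.$$
Part (c) follows at once.

For (a), take $f_p=0$ and expand $|f_i-f_j|^2$. Since the rows of $\rho$ sum to one before and after closing,
$$\mathcal E(S^p)-\mathcal E(S)=-2\operatorname{Re}(\tau l)-|\tau|^2|d_p|^2,\qquad l=\sum_{i,j}(f_i\cdot f_j)S_{ip}\bar S_{ij}S_{jp}.$$
Now use $|l|\le e_p$ and $|d_p|^2\le m_pe_p$.

For (b), $\mathbb E\rho_{ij}(S^p)=\rho_{ij}+\rho_{ip}\rho_{pj}/m_p$. The mean change is therefore
$$\frac1{2m_p}\sum_{i,j\ne p}\rho_{ip}\rho_{pj}\big[\Psi(f_i,f_j)-\Psi(f_i,f_p)-\Psi(f_p,f_j)\big].$$
With $u=f_i-f_p$ and $v=f_j-f_p$, the bracket equals $\partial_1\partial_2\Psi(f_p,f_p)[u,v]+O(|u||v|(|u|+|v|))$. The Schwarz inequality gives (b). $\square$

A *state* is a network together with a finite set $I$ of *active* ports. Closing $J\subset I$ gives the state $(S^J,I\setminus J)$. The *drop* of a state is
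$$\Delta(S)=\mathcal E(S)-\mathbb E\,\mathcal E(S^I).$$
By Lemma 5.1(a), $\Delta\ge0$. Suppose that active ports are closed one at a time, by a rule that does not look at unused phases. Then the final state $S'$ satisfies
$$\Delta(S)=\mathbb E\Delta(S')+\mathbb E\sum_{\text{steps}}|d_p|^2/m_p.\tag{5.2}$$

We first describe the states with a small drop. Let $f$ be scalar with $|f|\le1$, and put $F=\operatorname{diag}f$ and $K=S^*FS-F$. Then $K$ is Hermitian, $K_{pp}=d_p$, and $\sum_q|K_{qp}|^2=e_p\le4m_p$. Define
$$X_1=\sum|K_{pp}|,\qquad X_2=\sum|K_{pq}||S_{pq}|,\qquad X_3=\sum|K_{pq}||S_{pw}||S_{wq}|,$$
where the sums run over distinct active ports. Note that $X_1,X_2\le2m(I)$.

Call a function $X$ of the state *negligible* if, for every $M$, its supremum over all $f$ and all states with $m(I)\le M$ and $\Delta\le\delta$ tends to zero with $\delta$. No bound is imposed on the number of active ports.

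**Lemma 5.2 (Rigidity)** *$X_1$, $X_2$ and $X_3$ are negligible.*

**Proof:** *Step 1.* The energy $\mathcal E(S^I)$ does not depend on the values of $f$ on $I$. Add $u\operatorname{sign}d_p$ to $f_p$ for each $p\in I$. This changes $\mathcal E(S)$ by at most $-2uX_1+2u^2m(I)$, and the new drop is nonnegative. Optimizing over $u$ gives $X_1^2\le2m(I)\Delta$.

*Step 2.* For an active port $q$, let $h_q(\theta)=m_q^2|1-S_{qq}\theta|^{-2}$. Then $h_q\le4$ and $\mathbb Eh_q=m_q$. Let $\mathbb E_q^*$ denote expectation when $\theta_q$ has density $h_q/m_q$, and put
$$X^\sharp(S)=\sum_{q\in I}m_q\,\mathbb E_q^*X(S^q).$$
We claim that if $X$ is $X_1$ or $X_2$ and is negligible, then $X^\sharp$ is negligible.

First consider closing a set $J\subset I$ in an arbitrary state. Let $\Pi$ project onto $I\setminus J$, and put
$$D=S^J\Pi-S\Pi,\qquad s^2=\|D\|_2^2+m(J).$$
By (5.1), $\mathbb Es^2\le3m(J)$. The matrices $\Pi S\Pi$ and $\Pi K\Pi$ change by at most $s$ and $2s$ in Hilbert–Schmidt norm. The entry $K_{pp}$ changes by at most $4\sqrt{m_p}\,\|D|p\rangle\|+2\|D|p\rangle\|^2$. The terms of $X$ involving a port of $J$ add up to at most $4m(J)$. Therefore
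$$X(S^J)\ge X(S)-C\big(m(I)^{1/2}s+s^2\big).\tag{5.3}$$

Now let $m(I)\le M$, and let $J$ contain each active port independently with probability $\epsilon$. Put
$$h=\sum_{q\in J}h_q(\theta_q),\qquad\hat X=\min(X,2M+8).$$
By Lemma 5.1(c), the active ports of each state $S^q$ have total mass at most $M+4$, so $\hat X(S^q)=X(S^q)$. In the $q$th term of $h$, close $q$ first and then apply (5.3) to $S^q$. This gives
$$\epsilon\big(X^\sharp(S)-C_M\sqrt\epsilon\big)\le\mathbb E\big[h\hat X(S^J)\big]\le C_M\big(\mathbb E\hat X(S^J)\big)^{1/2},$$
where the last step uses $\mathbb Eh^2\le4M+M^2$.

The state $S^J$ has mean active mass at most $M$ and mean drop at most $\Delta(S)$. By Markov's inequality and the negligibility of $X$, the right side tends to zero uniformly with $\Delta(S)$. Since $\epsilon$ is arbitrary, the claim follows.

*Step 3.* When $w$ is closed, the input $|q\rangle$ becomes $|q\rangle+\tau S_{wq}|w\rangle$. The incoming and outgoing amplitudes at $w$ differ only by the phase $\theta_w$. Hence, for $p,q\ne w$,
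$$K_{pq}(S^w)=K_{pq}+\tau K_{pw}S_{wq}+\bar\tau\bar S_{wp}K_{wq}+|\tau|^2\bar S_{wp}S_{wq}K_{ww}.\tag{5.4}$$
Under $\mathbb E_w^*$ we have $m_w\tau=\bar S_{ww}+\theta'$, with $\theta'$ uniform.

Take $q=p$ in (5.4). The Fourier coefficient of $\theta'$ gives
$$\mathbb E_w^*|K_{pp}(S^w)|\ge|K_{pw}S_{wp}|/m_w-\rho_{pw}|K_{ww}|/m_w^2.$$
Multiply by $m_w$ and sum over $p$ and $w$. We obtain $X_2\le X_1^\sharp+X_1$, so $X_2$ is negligible.

Now take $q\ne p$. The first three terms of (5.4) are harmonic in $\tau$, and $\tau=0$ lies inside the circle traced by $\tau$. Consequently
$$\sup_{\theta'}|K_{pq}(S^w)|\ge|K_{pq}|-4|S_{wp}S_{wq}K_{ww}|/m_w^2 .$$
Also $\sup_{\theta'}|S^w_{pq}|\ge|S_{pw}S_{wq}|/m_w$. Both functions are trigonometric polynomials of degree at most one. By compactness, any two such polynomials satisfy $\mathbb E|UV|\ge c\sup|U|\sup|V|$. Multiplying by $m_w$ and summing gives $X_3\le CX_2^\sharp+4X_1$. So $X_3$ is negligible. $\square$

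The next proposition says that energy carried by short jumps, far from the inactive ports, is always partly lost. Let $f$ take values in a fixed ball of $\mathbb R^3$. Fix a smooth compactly supported function $\phi:\mathbb R^3\to[0,1]$, and put
$$\Psi_4(u,v)=|u-v|^4,\qquad\Psi_\phi(u,v)=\phi(u)\phi(v)|u-v|^2 .$$

**Proposition 5.3** *Given $\sigma,\epsilon,b>0$, there are $\delta,c>0$ with the following property. If all ports with $\operatorname{dist}(f_p,\operatorname{supp}\phi)\le2b$ are active, and*
$$\mathcal E\le\sigma,\qquad\langle\Psi_4\rangle\le\delta,\qquad\langle\Psi_\phi\rangle\ge\epsilon,$$
*then $\Delta\ge c$.*

**Proof:** We first show that every state with the stated property of the active ports, and with $\mathcal E\le2\sigma$ and $m(I)\le M$, satisfies
$$\langle\Psi_\phi\rangle\le o_M(\Delta)+C\langle\Psi_4\rangle^{1/2}.\tag{5.5}$$
Here $o_M(\Delta)\to0$ as $\Delta\to0$, and $C$ does not depend on $M$.

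Let $\Pi_0$ project onto the ports with $f_p\in\operatorname{supp}\phi$, let $\Pi_1$ project onto those with $f_p$ within $b$ of this set, and let $\Pi_I$ project onto $I$. Put
$$s^2=\sum_{|f_i-f_j|>b}\rho_{ij}\le2b^{-4}\langle\Psi_4\rangle.$$
For one component $F$ of $f$, let $Z=[F,S]\Pi_0$, so that $S^*Z=K\Pi_0$. Then $\|(1-\Pi_1)Z\|_2\le Cs$ and $\|(1-\Pi_I)S^*\Pi_1\|\le s$. Hence both $\Pi_IS^*Z$ and $S^*\Pi_IZ$ lie within $Cs$ of $S^*Z$ in Hilbert–Schmidt norm. Taking their inner product,
$$\|Z\|_2^2-Cs\le\sum_{p,q,w\in I}|K_{qp}||S_{wq}||f_w-f_p||S_{wp}|\le C(X_1+X_2+X_3).$$
Indeed, the terms with $w=p$ vanish, and those with $q=p$ or $w=q$ are bounded by $CX_1$ or $CX_2$. The sum of $\|Z\|_2^2$ over the three components is at least $2\langle\Psi_\phi\rangle$. The drop of each component is at most $\Delta$. So Lemma 5.2, applied after rescaling $f$, gives (5.5).

We now reduce a general state to this case. Let $M>10$. As long as $m(I)>M$ and $\mathcal E\le2\sigma$, close an active port that minimizes $e_p/m_p$. This port has $e_p/m_p\le4\sigma/m(I)$.

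By Lemma 5.1(c), each step changes $m(I)$ by at most $5$, and lowers its mean by at least $m_p$. By convexity, the mean of $m(I)^{-1/2}$ rises by at least $\frac12m_p\,m(I)^{-3/2}$. Hence
$$\mathbb E\sum_{\text{steps}}e_p^{3/2}m_p^{-1/2}\le C\,\mathbb E\sum_{\text{steps}}m_p\,m(I)^{-3/2}\le CM^{-1/2}.$$
Since $e_p/m_p$ is bounded, the same estimate holds for $\sum e_p^2/m_p$.

Let $S'$ be the final state. By Lemma 5.1(b) and (5.2), the means of $\langle\Psi_4\rangle$ and $\langle\Psi_\phi\rangle$ have changed by at most $C(\Delta+M^{-1/2})$. By Lemma 5.1(a), $\mathcal E(S')\le\sigma+\xi$, where $\xi$ is the final value of a martingale with $\mathbb E\xi^2\le CM^{-1/2}$. On the event $\mathcal E(S')>2\sigma$ we have $\mathcal E(S')\le2\xi^2/\sigma$. This event therefore contributes at most $CM^{-1/2}$ to the mean of $\langle\Psi_\phi\rangle$. On its complement (5.5) applies. Altogether, for $\Delta\le 1$,
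$$\epsilon\le\mathbb E\min\big(o_M(\Delta(S')),2\sigma\big)+C(\delta+\Delta+M^{-1/2})^{1/2}.$$
Choose $M$ large and then $\delta$ small. Since $\mathbb E\Delta(S')\le\Delta$, this inequality fails when $\Delta$ is sufficiently small. $\square$

For the rest of this section $S$ is a symmetric unitary in $\mathcal S$, and all errors are uniform in $S$. We write $O(L^{-\infty})$ for a quantity that is smaller than every power of $L^{-1}$.

Let $\Lambda$ be a half-open square of side $L$, and let $3\Lambda$ be the concentric square of side $3L$. The *core* $\Lambda^\circ$ consists of the ports of $\Lambda$ at distance at least $\sqrt L$ from its complement. Define
$$\varepsilon(\Lambda)=\frac1{2L^2}\sum_{j\in\Lambda\setminus\Lambda^\circ}\ \sum_{i\in3\Lambda\setminus\Lambda^\circ}\rho_{ij}(S^{\Lambda^\circ})\,|i-j|^2,\qquad a(L)=\sup_{S,\Lambda}\mathbb E\,\varepsilon(\Lambda).$$
The variable $\varepsilon(\Lambda)$ is at most $CL^2$, and it depends only on the phases in $\Lambda^\circ$.

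Different cores hardly interact. To see this, apply (5.1) to column $i$. For $i,j\notin A$ we get
$$\mathbb E\rho_{ij}(S^A)\le2\rho_{ij}+4\rho(i,A).\tag{5.6}$$
Hence, in $S^{\Lambda^\circ}$, the jumps from $\Lambda$ to the outside of $3\Lambda$ have total mean weight $O(L^{-\infty})$.

Now let $A$ be the union of the cores of at most $L^6$ disjoint squares $\Lambda_l$ of side $L$. Put $S^{(j)}=S^{\Lambda_l^\circ}$ if $j\in\Lambda_l$, and $S^{(j)}=S$ if $j$ is in none of the squares. Then
$$\sum_{j\notin A}\mathbb E\big\|S^A|j\rangle-S^{(j)}|j\rangle\big\|=O(L^{-\infty}).\tag{5.7}$$
For $j$ outside the squares this follows from (5.1). For $j\in\Lambda_l$, apply (5.1) to the network $S^{\Lambda_l^\circ}$ and then use (5.6). Every port of another core is at distance at least $\sqrt L$ from both $j$ and $\Lambda_l^\circ$.

**Proposition 5.4** *$a(L)\to0$ as $L\to\infty$.*

**Proof:** Fix a smooth map $\mathsf f:\mathbb R^2\to\mathbb R^3$ which is constant outside a bounded set and equals $(x,0)$ on $[-1,2]^2$. We also require $|\mathsf f(x)-\mathsf f(x')|\ge\frac12$ for $x\in[0,1]^2$ and $x'\notin[-1,2]^2$.

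Let $\Lambda=x_0+[0,R)^2$ and $f_j=\mathsf f((j-x_0)/R)$. Then $\mathcal E(S)\le C$ uniformly in $R$. This is where the dimension is used. Put $\mathcal E_{\rm out}=\frac12\sum_{p\notin\Lambda}e_p(S)$. By (5.6) and (5.7),
$$\mathbb E\,\mathcal E(S^{\Lambda^\circ})=\mathcal E_{\rm out}+\mathbb E\,\varepsilon(\Lambda)+o(1).\tag{5.8}$$
Lemma 5.1(a) now shows that $a_*=\limsup a(L)$ is finite.

Let $L=R^{1/4}$. Let the $\Lambda_l$ be the squares of a grid of mesh $L$ that lie in $\Lambda$ at distance at least $\sqrt R$ from its complement. Let $A$ be the union of their cores. We regard $S^A$ as a state with active set $\Lambda^\circ\setminus A$.

The $\varepsilon(\Lambda_l)$ are independent, so $(L/R)^2\sum_l\varepsilon(\Lambda_l)$ has variance at most $CL^6/R^2\to0$. Its mean $\bar a$ is at most $a(L)$. The part of $\Lambda$ not covered by the small squares has relative area $o(1)$. By (5.6) and (5.7), with errors tending to zero in $L^1$,
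$$\mathcal E(S^A)=\mathcal E_{\rm out}+\bar a+o(1),\qquad\langle\Psi_4\rangle_{S^A}=o(1).\tag{5.9}$$

Fix a small $b>0$. Let $\phi$ equal one on $[4b,1-4b]^2\times\{0\}$ and vanish at distance more than $b$ from this set. For large $R$, all remaining ports with $f_p$ within $2b$ of $\operatorname{supp}\phi$ are active. Applying the same argument to the small squares away from the boundary gives
$$\langle\Psi_\phi\rangle_{S^A}\ge\bar a-Cb\,a(L)-o(1).$$

Fix $\epsilon>0$ and put $\epsilon'=2\epsilon+Cb(a_*+1)$. If $\bar a\ge\epsilon'$, then Proposition 5.3 applies to $S^A$ with probability tending to one. In that case $\mathbb E\Delta(S^A)\ge c-o(1)$, with $c>0$ independent of $R$. In every case, (5.8) and (5.9) give
$$\mathbb E\,\varepsilon(\Lambda)=\bar a-\mathbb E\Delta(S^A)+o(1).$$
Therefore $a(R)\le\max(a(R^{1/4})-c,\epsilon')+o(1)$, and so $a_*\le\max(a_*-c,\epsilon')$. It follows that $a_*\le\epsilon'$, which is arbitrarily small. $\square$

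## 6 An Application of the Fractional Moment Method

We first turn Proposition 5.4 into decay faster than any power. We then obtain exponential decay by the method of [AM, ASFH]. The following bound is a unitary form of [AENSS, Lemma 3.1]; see also [O].

**Lemma 6.1** *Let $r$ be a finite contraction matrix, $T$ a matrix, $u$ a vector and $0<s<1$. Then*
$$\mathbb E\|T(\Theta^{-1}-r)^{-1}u\|^s\le C_s\|T\|_2^s\|u\|^s.$$

**Proof:** Multiplying all the phases by one further uniform phase $\theta$ preserves their law. It therefore suffices to average $\|T(1-\theta r)^{-1}u\|^s$ over $\theta$, for arbitrary $T$ and $r$.

The function $\langle v,(1-\theta r)^{-1}v\rangle$ has nonnegative real part in the disc and equals $\|v\|^2$ at the origin. Kolmogorov's inequality and polarization give
$$\mathbb E|\langle v,(1-\theta r)^{-1}u\rangle|^s\le C_s\|v\|^s\|u\|^s.$$
Take $v=T^*g$, with $g$ a standard complex Gaussian vector, and average over $g$. $\square$

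In particular $\mathbb E|\Gamma_A(x,y)|^s\le C_s$. This remains true conditionally on all phases other than $\theta_x$ and $\theta_y$, since the other ports can be closed first. Let $V=V(x)$ be the set of ports with $|v-x|_\infty\le R$.

**Lemma 6.2** *Uniformly over symmetric unitary $S\in\mathcal S$, over $x$, and over $v\in V$ with $|v-x|_\infty\ge R/2$,*
$$\mathbb E|\Gamma_V(v,x)|^{3/4}=O(R^{-\infty}).$$

**Proof:** Take $x$ as the origin and use the maximum norm. Since the moment of order $7/8$ is bounded, it is enough to treat the exponent $1/4$.

Put $w=R^{1/8}$ and $R_k=2^k\sqrt R$ for $0\le k\le n$, where $R/8<R_n\le R/4$. Define
$$D_k=\{|y|<R_k\},\qquad O_k=\{R_k\le|y|<R_k+2w\},\qquad A_k=D_{k+1}\setminus(D_k\cup O_k).$$
Let $T_k$ be the block of $S^{A_k}$ from $O_k$ to $O_{k+1}$. We claim that $\mathbb E\|T_k\|_2^2\to0$ as $R\to\infty$, uniformly in $k$.

Put $L=R_k/8$, and tile $\{10L\le|y|\le14L\}$ by squares of side $L$. Let $f$ equal one for $|y|\le11L$ and zero for $|y|\ge13L$, and let it be linear in $|y|$ in between. After the cores are closed, (5.6) and (5.7) bound the mean energy of $f$ by $Ca(L)+o(1)$. Closing the rest of $A_k$ does not increase it. The final energy is at least $\|T_k\|_2^2$, so the claim follows from Proposition 5.4.

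Now delete the entries of $S$ of range greater than $w$, and multiply by a factor $1-O(R^{-\infty})$ to obtain a contraction. By the resolvent identity, the Schwarz inequality and Lemma 6.1, this changes the $\frac14$-moments of $\Gamma_V(v,0)$ and $\|T_k\|_2$ by $O(R^{-\infty})$. We work with the truncated matrix from here on.

Put $u_k=S_{O_kD_k}\Gamma_{D_k}|0\rangle$. The band $O_k$ separates $D_k$ from $A_k$. Closing $D_k\cup A_k$ first and $O_k$ last, we find
$$u_{k+1}=T_k(\Theta_{O_k}^{-1}-r_k)^{-1}u_k,$$
where $r_k$ is a contraction independent of the phases in $O_k$. The factors $T_k$ and $u_k$ depend on the phases in the disjoint sets $A_k$ and $D_k$. Lemma 6.1 therefore gives
$$\mathbb E\|u_{k+1}\|^{1/4}\le C\,\mathbb E\|T_k\|_2^{1/4}\;\mathbb E\|u_k\|^{1/4}=o(1)\,\mathbb E\|u_k\|^{1/4}.$$
We have $n\ge\frac12\log_2R-3$, and $\mathbb E\|u_0\|^{1/4}$ is polynomially bounded in $R$. Hence $\mathbb E\|u_n\|^{1/4}=O(R^{-\infty})$.

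Finally, $\Gamma_V(v,0)=\langle v|(\Theta^{-1}_{V\setminus D_n}-r)^{-1}u_n\rangle$ for a contraction $r$ depending only on the phases in $D_n$. One more use of Lemma 6.1 completes the proof. $\square$

**Proof of Theorem 4.2:** Put $b_v=(\mathbb E|\Gamma_V(v,x)|^{3/4})^{1/3}$, and fix a large $R$. The number $b_v$ is a continuous function of the contraction $S_{VV}$, because Lemma 6.1 gives uniform integrability. These contractions form a compact set, and $b_v$ is unchanged under conjugation by a diagonal unitary. By Lemma 6.2, we can therefore choose $\delta$ so that $b_v\le R^{-10}$ whenever $|v-x|_\infty\ge R/2$. For the other $v$ we have $b_v\le C$.

Let $A$ be a finite set containing $x$ and a port $y\notin V$. Put $A'=A\cap V$ and $A''=A\setminus V$. Two applications of the resolvent identity give
$$\Gamma_A(y,x)=\sum_{u',v'}\Gamma_{A''}(y,u')S_{u'v'}\Big[\Gamma_{A'}(v',x)+\sum_{u,v}\Gamma_A(v',u)S_{uv}\Gamma_{A'}(v,x)\Big],\tag{6.1}$$
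where $u,u'\in A''$ and $v,v'\in A'$.

We need two observations. First, $\Gamma_{A'}(v,x)$ is obtained from the analytic function $\Gamma_V(v,x)$ by setting the phases in $V\setminus A'$ equal to zero. By subharmonicity, its $\frac34$-moment is at most $b_v^3$.

Second, as a function of $\theta_u$, the entry $\Gamma_{A''}(y,u')$ has the form $(a+a'\theta_u)/(1-r\theta_u)$ with $|r|\le1$. Its $L^{3/4}$ and $L^{1/4}$ quasi-norms are both comparable to $|a|+|a'|$.

In each term of (6.1), apply Hölder's inequality with three equal exponents to the integral over the phases in $A'\cup\{u\}$. The factor $\Gamma_A(v',u)$ contributes a constant. We obtain
$$\mathbb E|\Gamma_A(y,x)|^{1/4}\le\sum_{u'}\mathsf k(x,u')\,\mathbb E|\Gamma_{A''}(y,u')|^{1/4},$$
where
$$\mathsf k(x,u')=C\sum_{v'\in V}|S_{u'v'}|^{1/4}\Big[b_{v'}+\sum_{u\notin V,\,v\in V}|S_{uv}|^{1/4}b_v\Big].$$
By the decay of $S$,
$$\sum_{u'\notin V}\mathsf k(x,u')e^{|u'-x|/R}\le CR^4(R^{-10}+e^{-cR})\le\tfrac12$$
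if $R$ was chosen large enough.

Fix $y$ and a finite set $A_0$. Maximize $e^{|x-y|/R}\,\mathbb E|\Gamma_A(y,x)|^{1/4}$ over $A\subset A_0$ and $x\in A$. By the last inequality, a positive maximum can only be attained when $y\in V(x)$, where it is at most $C$. Since $\|S\|<1$, the matrices $\Gamma_A$ converge strongly to $\Gamma$ as $A$ increases to $\mathcal Y$. This proves the exponential bound.

For the second moment, write $\Gamma|x\rangle=\psi/(\theta_x^{-1}-r)$. Here $\psi_x=1$, $\psi_j=\theta_j(S\psi)_j$ for $j\ne x$, and $r=(S\psi)_x$. Neither $\psi$ nor $r$ depends on $\theta_x$, and
$$1-|r|^2=\|\psi\|^2-\|S\psi\|^2\ge(1-\|S\|^2)\|\psi\|^2.$$
Averaging over $\theta_x$ alone, we get
$$(1-\|S\|^2)\,\mathbb E_x|\Gamma(y,x)|^2\le\frac{|\psi_y|^2}{\|\psi\|^2}\le|\psi_y|^{1/4}\le\mathbb E_x|\Gamma(y,x)|^{1/4}.\qquad\square$$

## 7 The Hall Conductance

We compute the Hall conductance by switching off the impurities.

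**Lemma 7.1** *Let $B>0$. Suppose that $E'<E$ are regular on $(0,1]$ and are not Landau levels. Then $\mathrm{Ch}(P_{(E',E]})$ is the number of Landau levels between them.*

**Proof:** Let $P^t$ be the projection of $H^t$ onto $(E',E]$. Write it as the integral of the resolvent around a rectangle that crosses the real axis at $E'$ and $E$ and has height less than $\eta_0$.

On the vertical sides, use (4.3) and
$$\|\chi_xG\chi_0\|\le|\operatorname{Im}\zeta|^{-3/4}\|\chi_xG\chi_0\|^{1/4}.$$
On the horizontal sides, $(\alpha/t-Q(\zeta))^{-1}$ is bounded uniformly in $\alpha$ and $t$. There Lemma A.1, applied to $M(\alpha/t)$ with its parameter $t$ set to one, gives deterministic exponential decay. Hence $\mathbb E\|\chi_xP^t\chi_0\|\le Ce^{-\mu|x|}$ uniformly in $t\in[0,1]$. By (2.5), the series (2.7) converges uniformly in $t$.

Almost surely every $\alpha_y$ is nonzero. Then $(\alpha/t-Q(i))^{-1}$ is strongly continuous in $t$ and tends to zero as $t\downarrow0$. By (2.3), $(H^t-i)^{-1}$ is strongly continuous on $[0,1]$, and $(H^t-i)^{-1}\chi_x$ is continuous in Hilbert–Schmidt norm. For each fixed $t$, the endpoints $E',E$ are almost surely not eigenvalues. So $P^t\chi_x$ is almost surely continuous at that $t$ in Hilbert–Schmidt norm.

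By dominated convergence, the integer $\mathrm{Ch}(P^t)$ is continuous in $t$. At $t=0$ it counts the Landau levels in $(E',E]$. $\square$

**Proof of Theorem 2.1:** Propositions 4.3(i) and 4.4, with a finite covering argument, show that compact intervals without Landau levels are localized. A countable set carries no continuous spectrum, so (a) follows. Part (b) is Lemma 7.1. Part (d) follows in the same way from the stability statement in Proposition 4.3.

It remains to finish (c) for $\Phi=1$. Put $P_\delta=P_{(E_n-\delta,E_n+\delta]}$. By (b) and (2.8), for all small $\delta$,
$$\sum_x|x|^2\,\mathbb E\|\chi_xP_\delta\chi_0\|_2^2\ge c>0.\tag{7.1}$$
By Lemma 3.1 and (2.5), $\mathbb E\|P_\delta\chi_0\|_2^2\to0$. Hence $\ell\to\infty$.

If a neighbourhood of $E_n$ were localized, then (2.5), (2.6) and dominated convergence would make the left side of (7.1) tend to zero. This is a contradiction. $\square$

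**Proof of Theorem 2.2(a) and (c):** Cover $[E_-,E_*]$ by finitely many of the neighbourhoods in Proposition 4.3(ii), and use Proposition 4.3(iii) below $E_-$. This gives $B_0>0$ such that every $E\le E_*$ is regular on $\{1\}$ for $B\le B_0$. Proposition 4.4 then gives localization.

On such an interval, no fixed energy is an eigenvalue with positive probability. By (2.5), (2.6) and dominated convergence, the integer $\mathrm{Ch}(P_{[E',E]})$ is continuous in $E$. It vanishes at $E=E'$, and so it vanishes throughout.

Part (c) follows from Proposition 4.3(iii) and Lemma 7.1. $\square$

## Appendix A. Bounds for the Open System

**Lemma A.1** *Suppose that $\|\chi_xM\chi_{x'}\|\le Ce^{-c|x-x'|}$ for $x\ne x'$, and that $\|M^{-1}\|\le C$. Then the blocks of $M^{-1}$ decay exponentially, with constants depending only on $c$, $C$ and $\mathcal L$.*

**Proof:** This is the Combes–Thomas argument. Conjugate $M$ by $\sum_xe^{\mu u(x)}\chi_x$, where $u$ is bounded and $1$-Lipschitz. By Schur's test this changes $M$ by $O(\mu)$ in norm. For small $\mu$, the conjugated inverse is therefore bounded uniformly in $u$. $\square$

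**Proof of Proposition 4.3:** We first consider the point $(B,E)$ itself, and write $M=M(\bar z)$.

In case (i), the phases $e^{iB\,y'\wedge y/2}$ equal $\pm1$, so $Q(E)$ is real symmetric. The Schur complement $\bar z-tQ(E)$ has imaginary part at most $-c$. Thus $N$ is bounded uniformly in $z$ and $t$, and $N_{22}$ is symmetric.

In case (ii), $M$ is complex symmetric. Let $\psi=(h,\xi)$. The imaginary part of $\langle\psi,M\psi\rangle$ gives $\|\xi\|^2\le C\|\psi\|\|M\psi\|$. Lemma B.1 gives $\|h\|\le C(\|\xi\|+\|M\psi\|)$. Hence $\|M\psi\|\ge c\|\psi\|$, and the same holds for $M^*$.

In both cases, Lemmas 4.1 and A.1 show that $S$ is a symmetric isometry, hence unitary, with uniform exponential decay.

Let $M'$ be the corresponding operator at a nearby point $(B',\zeta)$. For $p\in\mathbb R^2$, let $M'_p$ be its conjugate by multiplication with $e^{i(B'-B)p\wedge x/2}$. We choose the direction of conjugation so that, relative to $M$, the kernel has the extra phase $e^{i(B'-B)(x'-p)\wedge(x-p)/2}$. The only other changes are in $k$, in the profile (2.1) and in the diagonal of $Q_*$. By dominated convergence in (2.1), for each fixed $L$,
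$$\|(M'_p-M)\mathbf 1_{|x-p|\le L}\|\to0\qquad\text{as }(B',\zeta)\to(B,E),\tag{A.1}$$
uniformly in $p$, $z$ and $t$.

Take a smooth partition $\sum_j\vartheta_j^2=1$ on the scale $L$. The decay of the kernel gives $\sum_j\|[M',\vartheta_j]\psi\|^2\le CL^{-2}\|\psi\|^2$. Fix $L$ large and apply (A.1) to each $\vartheta_j\psi$. We obtain $\|M'\psi\|\ge c\|\psi\|$ in a neighbourhood of $(B,E)$, and likewise for the adjoint.

Lemma A.1 now gives common constants $C_0,\kappa$ in this neighbourhood. These determine $R$ and $\delta$ in Theorem 4.2. Finally,
$$\big((M'_p)^{-1}-N\big)|y\rangle=(M'_p)^{-1}(M-M'_p)N|y\rangle.$$
By (A.1) and the decay of $N$, this tends to zero uniformly for $|y-p|_\infty\le R$. Shrinking the neighbourhood gives the hypothesis of Theorem 4.2. This proves (i) and (ii).

For (iii), let $\epsilon>0$. We have $|Q(\zeta)_{yy'}|\le\epsilon e^{-|y-y'|}$ for $y\ne y'$ and $\zeta$ near $E$. When $E$ is very negative, this follows from (2.1) at every field. When $E=0$ or $2B$ and $B$ is large, it follows from the scaling $g_{B,\zeta}(r)=g_{1,\zeta/B}(\sqrt B\,r)$.

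Expand $(\bar z-tQ)^{-1}$ about its diagonal. For small $\epsilon$, this shows that $N$ is bounded and that $S\in\mathcal S(2,\frac12)$. It also shows that $S$ is within $C\epsilon$ of the diagonal matrix with entries $(z_y-tQ_{yy})/(\bar z_y-tQ_{yy})$. These entries approach the unit circle as $\operatorname{Im}\zeta\downarrow0$, and a diagonal unitary is symmetric. Choosing $\epsilon$ small compared with $\delta$ completes the proof. $\square$

## Appendix B. Bloch Waves Vanishing on the Impurities

In this appendix $B=0$ and $k=E+\lambda$.

**Lemma B.1** *If no Bloch wave of energy $E$ vanishes on $\mathcal Y$, then*
$$\|h\|\le C\big(\|(k^{-1}-G_*)h\|+\|\gamma_*^*h\|\big).$$

**Proof:** The operator $(k^{-1}-G_*)^2+\gamma_*\gamma_*^*$ is periodic and nonnegative. Its Floquet fibres equal $k^{-2}$ plus a compact operator, and they depend norm-continuously on the quasi-momentum. A vector in the kernel of a fibre satisfies $-\nabla^2h=Eh$ and $h|_{\mathcal Y}=k\gamma_*^*h=0$, so it is zero. By compactness of the Brillouin zone, the fibres are uniformly positive. $\square$

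**Lemma B.2** *Theorem 2.2(b) holds.*

**Proof:** A Bloch wave of energy $E$ has the form $e^{ip\cdot x}\sum c_qe^{iq\cdot x}$. The sum runs over the points $q$ of the dual lattice on the circle $|p+q|^2=E$.

For almost every lattice, the three coefficients of the quadratic form $|q|^2$ in a lattice basis are rationally independent. We claim that then no four points $q_1,\dots,q_4$ lie on a circle. If they did, no three would be collinear. There would be nonzero integers $n_a$ with $\sum n_a=0$ and $\sum n_aq_a=0$, and concyclicity would give $\sum n_a|q_a|^2=0$. By rational independence, $\sum n_au(q_a)=0$ for every quadratic polynomial $u$. This fails for a product of two linear functions that vanishes at exactly three of the points.

A Bloch wave thus has at most three terms. For each triple of distinct dual points, $\det(e^{iq_a\cdot y_b})_{a,b\le3}$ is a nonzero trigonometric polynomial in $(y_1,y_2,y_3)$. For almost every choice of the impurities $y_b$, none of these countably many determinants vanishes. Then no nonzero Bloch wave vanishes on $\mathcal Y$.

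For $\mathcal Y=\mathbb Z^2$ and $E<\pi^2$, the circle contains at most one dual point, and a plane wave has no zeros. At $E=\pi^2$, the wave $\sin\pi x_1$ vanishes on $\mathcal Y$. $\square$
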